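# On the distribution of closed $k$-surfaces in negatively curved $3$-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract:** The quasicomplete surfaces of constant extrinsic curvature $k$ in a closed, negatively curved $3$-manifold, together with their degenerations, make up a compact lamination, which Labourie introduced as an analogue of the geodesic flow. We solve his problem of determining the growth rate of its compact leaves, and we study how they are distributed. We show that every invariant measure is a limit of closed $k$-surfaces, and that the number of closed $k$-surfaces of energy at most $T$ lying near a given measure grows like $T^{hT}$, where $-h$ is its mean Euler characteristic. When the ambient manifold is hyperbolic, the entropy is equal to $(1-k)/2\pi\sqrt{k}$, and closed $k$-surfaces equidistribute if and only if the manifold contains no closed, totally geodesic surface.

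**1 - Introduction.** The closed geodesics of a closed, negatively curved manifold obey three classical laws. Their growth rate is the greatest entropy of an invariant measure, they equidistribute towards the measure realising it (see [6]), and they approximate every invariant measure (see [16]). In [12], Labourie showed that surfaces of constant extrinsic curvature provide a $2$-dimensional analogue of the geodesic flow, and in Section 1.2 of that paper he raised the problem of counting the closed ones. We establish here the counterparts of these three laws.

Choose $k>0$, and let $M$ be a closed, oriented, riemannian $3$-manifold of sectional curvature less than $-k$. By a *$k$-surface* we mean a connected, immersed surface $(S,e)$ of constant extrinsic curvature $k$ which is *quasicomplete*, in the sense that $\text{I}+\text{III}$ is complete (see [19]). We choose its unit normal $\nu$ so that $\text{II}$ is positive, and we identify the surface with its *Gauss lift* $\hat e:=(e,\nu)$ in the unit sphere bundle $S_1M$. Gauss lifts may degenerate to *tubes*, that is, to covers of unit normal bundles of complete geodesics. We call a simply-connected $k$-surface or tube a *sheet*.

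*Labourie space* $\mathcal L$ is the space of marked sheets $(S,p)$ in $M$, with the Cheeger–Gromov topology. It is a compact lamination, whose leaves are traced out by moving the marked point. Apart from tubes about closed geodesics, its compact leaves are the closed $k$-surfaces which are *primitive*, that is, which cover no other.

Let $H$ denote the mean of the principal curvatures. The form $w:=H\,\text{dArea}$ extends to a continuous, positive area form along all leaves, tubes included. The *energy* of a closed $k$-surface is $W(S):=\int_Sw$. A finite measure over $\mathcal L$ is *invariant* whenever it is locally the product of $w$ with a holonomy-invariant transverse measure. Let $\mathcal M$ denote the cone of such measures, with the weak topology, and let $\mathcal M_1$ denote the compact set of those of unit mass. Pushing $w$ forward, every closed $k$-surface yields $\mu_S\in\mathcal M$ and $\overline\mu_S:=\mu_S/W(S)\in\mathcal M_1$.

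Let $\text{Sec}$ denote the sectional curvature of $M$ along the tangent plane at the marked point, and define
$$h(\mu):=\frac1{2\pi}\int_{\mathcal L}\frac{-\text{Sec}-k}{H}\,d\mu.\tag{1.1}$$
The integrand extends continuously by zero over tubes, so that $h$ is continuous. By the Gauss–Bonnet Theorem,
$$h(\overline\mu_S)=|\chi(S)|/W(S).\tag{1.2}$$
For $U\subseteq\mathcal M_1$, let $N(T,U)$ denote the number of primitive, closed $k$-surfaces such that $W(S)\leqslant T$ and $\overline\mu_S\in U$, and denote $N(T):=N(T,\mathcal M_1)$.

**Theorem 1.1**

*The following limit exists, and satisfies*
$$\text{Ent}_k(M):=\lim_{T\to\infty}\frac{\log N(T)}{T\log T}=\max_{\mu\in\mathcal M_1}h(\mu)=\sup_S\frac{|\chi(S)|}{W(S)},$$
*where $S$ ranges over all closed $k$-surfaces. When $M$ is hyperbolic, it is equal to $(1-k)/2\pi\sqrt k$.*

**Remark 1.1.** In Section 1.3 of [18], Smith asks whether Labourie's entropy admits a sharp estimate, and whether equality is rigid. If the sectional curvature is at least $-a$ then, since $H\geqslant\sqrt k$, Theorem 1.1 yields $\text{Ent}_k(M)\leqslant(a-k)/2\pi\sqrt k$, with equality in constant curvature. This estimate is not rigid (see Remark 5.1).

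Theorem 1.1 is a special case of our main result.

**Theorem 1.2**

*Every element of $\mathcal M_1$ is a limit of measures $\overline\mu_S$ of primitive, closed $k$-surfaces. Furthermore, for every non-empty, open subset $U$ of $\mathcal M_1$,*
$$\lim_{T\to\infty}\frac{\log N(T,U)}{T\log T}=\sup_{\mu\in U}h(\mu).$$

**Remark 1.2.** In particular, the ergodic measures of full support constructed by Labourie in [13] are limits of closed $k$-surfaces.

Suppose now that $M$ is hyperbolic. We call a $k$-surface *Fuchsian* whenever its lift to $\mathbb H^3$ is equidistant from a totally geodesic plane. The marked Fuchsian sheets form a sublamination $\mathcal F\cong S_1M$, whose normalised Liouville measure $\lambda$ is invariant. Let $\beta_T$ denote the average of $\overline\mu_S$ over all primitive, closed $k$-surfaces of energy at most $T$.

**Theorem 1.3**

*Suppose that $M$ is hyperbolic.*

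*(1) If $M$ contains no closed, immersed, totally geodesic surface, then $\beta_T$ converges to $\lambda$. In fact, for every neighbourhood $U$ of $\lambda$, there exists $c>0$ such that $N(T,U)/N(T)\geqslant1-T^{-cT}$ for all large $T$.*

*(2) Otherwise, every accumulation point of $(\beta_T)$ as $T\to\infty$ is carried by the countable union of the closed Fuchsian $k$-surfaces, and is thus singular with respect to $\lambda$.*

**Remark 1.3.** We do not determine how the mass is shared between these surfaces in the second case, nor when $h$ has a unique maximum in variable curvature.

Earlier counting results concern quasi-Fuchsian surfaces. Building on the work of Kahn–Marković [9] and Calegari–Marques–Neves [7], Alvarez–Lowe–Smith obtain rigid bounds for the growth of quasi-Fuchsian $k$-surfaces counted by area in [3], and of asymptotically Fuchsian ones counted by energy in [4]. The hyperbolic value in Theorem 1.1 agrees with the one that [9] yields for this subfamily. Likewise, Al Assal shows in [1] that the measures carried by $\mathcal F$ are limits of asymptotically Fuchsian surfaces, and Kahn–Marković–Smilga find in [10] a concentration phenomenon like that of Theorem 1.3 for nearly geodesic minimal surfaces counted by genus. A general closed $k$-surface, however, need not be $\pi_1$-injective, and is not determined by its homotopy class. Our results address the whole of Labourie's lamination, and they do not use the surface subgroup theorem.

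**2 - Acknowledgements.** Several ideas used below are borrowed. Counting triangulations for an upper bound and finite covers for a lower bound is the strategy of [9]. Joining $k$-surfaces by thin necks goes back to [12]. The use of compactness of Labourie space to obtain uniform estimates follows [19], and the proof of Lemma 4.3 adapts Brody's rescaling argument.

**3 - Labourie space.** The *asymptotic Gauss map* $\phi$ of a sheet in a Cartan–Hadamard manifold sends each point to the end-point of its normal ray. It is a local homeomorphism into the ideal boundary. We require three known results.

**Theorem 3.1, Labourie [11], [12]**

*$\mathcal L$ is a compact lamination.*

**Theorem 3.2, Labourie [12], Smith ([17], Theorem 1.2.6; [18], Theorem 1.2.2)**

*Choose $0<k<1$, let $Y$ be a simply-connected surface, and let $\phi:Y\to\hat{\mathbb C}$ be a local homeomorphism. If $(Y,\phi)$ is Möbius equivalent to $(\hat{\mathbb C},z)$, $(\mathbb C,z)$ or $(\mathbb C,\exp)$, then $\phi$ is the asymptotic Gauss map of no $k$-surface in $\mathbb H^3$. Otherwise, it is that of exactly one.*

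Since tubes correspond to $(\mathbb C,\exp)$, every sheet in $\mathbb H^3$ is determined by its asymptotic Gauss map.

**Theorem 3.3, Smith ([18], Theorems 1.1.1 and 1.2.2)**

*Let $X$ and $X'$ be Cartan–Hadamard $3$-manifolds whose sectional curvatures are bounded and at most $-1$, choose $k,k'\in\,]0,1[$, and let $\alpha:\partial_\infty X\to\partial_\infty X'$ be a homeomorphism. Replacing $\phi$ by $\alpha\circ\phi$ defines a leaf-preserving homeomorphism from the space of marked $k$-surfaces and tubes in $X$ to that of marked $k'$-surfaces and tubes in $X'$.*

This last result will reduce our problem to the hyperbolic case. Until the proofs of Theorems 1.1 and 1.2, we therefore suppose that $M=\mathbb H^3/\Gamma$ and that $0<k<1$. The letters $C$ and $c$ denote positive constants which may change from line to line.

We define a *$\Gamma$-surface* to be a surface with an atlas in $\hat{\mathbb C}$ whose transition maps lie in $\Gamma$. By Theorem 3.2, closed $k$-surfaces in $M$ identify with closed, connected $\Gamma$-surfaces of genus at least $2$, the developing map being $\phi$.

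View $\mathbb H^3$ as a hyperboloid in $\mathbb R^{3,1}$, and let $\sigma_x$ denote the visual metric of $x\in\mathbb H^3$ over $\hat{\mathbb C}$. Along any sheet, $\psi:=e+\nu$ is a null vector representing $\phi$. We furnish the sheet with the complete metric $g:=\langle d\psi,d\psi\rangle$, which coincides at each point $p$ with $\phi^*\sigma_{e(p)}$. By the Gauss and Codazzi equations,
$$g=\text{I}+2\text{II}+\text{III},\qquad K_g=\frac{k-1}{1+2H+k},\qquad w=\frac{H}{1+2H+k}\,\text{dArea}_g,\tag{3.1}$$
where $H=\infty$ over tubes. Thus $w$ is uniformly comparable to $\text{dArea}_g$ and, since $K_g\leqslant0$, every ball $B(p,R)$ of a sheet is a disk.

By Theorem 3.1, there exists $r>0$ such that, for every marked sheet $(S,p)$, the ball $B(p,r)$ embeds in $S_1M$, and $\phi$ maps it in a $2$-bilipschitz manner onto a subset of $(\hat{\mathbb C},\sigma_{e(p)})$ containing the disk of radius $r/2$ about $\phi(p)$. In particular, in a closed $k$-surface, every loop shorter than $r$ is contractible.

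We say that a round disk $D\subseteq\hat{\mathbb C}$ *lifts* to a sheet $S$ whenever there exists a continuous $s:D\to S$ such that $\phi\circ s=\text{Id}$. Let $g_D$ denote the Poincaré metric of $D$, define $t_k$ by $\tanh t_k=\sqrt k$, and denote $\kappa:=\exp(2t_k)$.

**Lemma 3.4**

*If $s$ is a lift of $D$, then $s^*g\leqslant\kappa g_D$. Equality holds when $S$ is Fuchsian and $D=\phi(S)$.*

**Proof:** By approximation, we may suppose that $s$ extends to $\overline D$. Let $P$ be the unit, spacelike vector such that $D$ is the set of null directions over which $\langle\cdot,P\rangle>0$, and denote $f:=\langle\psi,P\rangle$. Over $s(D)$, $g=f^2\phi^*g_D$. Since $f$ vanishes along the boundary, it attains an interior maximum $\exp(t)$. At this point, $P$ is orthogonal to the image of $d\psi$, so that $P=\cosh(t)\nu-\sinh(t)e$. When $S$ is a $k$-surface with shape operator $A$, the hessian of $f$ at this point is
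$$\text{I}\big((\text{Id}+A)\,\cdot\,,(\sinh(t)\text{Id}-\cosh(t)A)\,\cdot\,\big).$$
Since this is non-positive, $A\geqslant\tanh(t)\text{Id}$, and so $t\leqslant t_k$. When $S$ is a tube, $D$ omits both end-points of its geodesic, so that $\sinh(t)=\langle e,P\rangle\leqslant0$. Finally, in the Fuchsian case, $f$ is constant and equal to $\exp(t_k)$. $\square$

**Lemma 3.5**

*Let $(S_m,p_m)$ and $(S'_m,p'_m)$ be marked sheets in $\mathbb H^3$. Suppose that $R_m\to\infty$, and that $j_m:B(p'_m,R_m)\to S_m$ satisfy*
$$j_m(p'_m)=p_m,\qquad\phi_m\circ j_m=\phi'_m,\qquad C^{-1}g'_m\leqslant j_m^*g_m\leqslant Cg'_m.$$
*If $(S'_m,p'_m)$ converges, then $(S_m,p_m)$ converges to the same limit.*

**Proof:** Let $(S',p')$ denote the limit. By definition of $r$, the visual metrics of $e_m(p_m)$ and $e'_m(p'_m)$ are uniformly comparable over some fixed disk about $\phi'(p')$. Since the visual metrics of a divergent sequence subconverge to zero away from a single point, $(e_m(p_m))$ is bounded.

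By Theorem 3.1 and the Arzelà–Ascoli Theorem, every subsequence thus has a further subsequence along which $(S_m,p_m)$ converges to some $(S,p)$, and $(j_m)$ converges to a map $j:S'\to S$ such that $j(p')=p$, $\phi\circ j=\phi'$ and $j^*g\geqslant C^{-1}g'$. Since $j^*g$ is complete, $j$ is a covering map, and thus a diffeomorphism. By Theorem 3.2, $(S,p)=(S',p')$, as desired. $\square$

**4 - Tilings.** We now encode $k$-surfaces using a finite alphabet. For $v\in S_1\mathbb H^3$, let $x_v$ denote its base point and $z_v$ the end-point of its ray. For nearby $v$ and $v'$, let $a(v,v')$ denote the shortest arc from $z_v$ to $z_{v'}$ in the visual metric of the mid-point of $x_v$ and $x_{v'}$. A *tile* is a closed triangle in $\hat{\mathbb C}$, with angles in $]0,2\pi[$, whose oriented boundary consists of arcs $a(v_1,v_2)$, $a(v_2,v_3)$ and $a(v_3,v_1)$. The *labels* $v_i$ are part of its data. The closure of the complement of a tile is again a tile, with the opposite boundary.

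**Lemma 4.1**

*There exists a $\Gamma$-invariant family of tiles, finite modulo $\Gamma$, such that every sheet and every closed $k$-surface admits a triangulation whose triangles are mapped by $\phi$ onto tiles of this family. Adjacent triangles give the same labels to their common vertices, and the Gauss lift of each triangle lies within bounded distance of its labels.*

*Furthermore, the triangulation of a sheet may be chosen at random, with a law which depends measurably on the sheet, and not on any marking.*

**Proof:** Choose $\epsilon\ll r$ so small that $\phi$ maps every ball $B(p,100\epsilon)$ in a $1.01$-bilipschitz manner into $(\hat{\mathbb C},\sigma_{e(p)})$. Let $X\subseteq S$ be $\epsilon$-separated and $\epsilon$-dense. Consider the lifts of round disks which contain no point of $X$ and which have at least three points of $X$ on their boundaries. Near any point $p$, these are the circumscribed disks of the usual Delaunay decomposition of $\phi(X\cap B(p,100\epsilon))$ in the round sphere $(\hat{\mathbb C},\sigma_{e(p)})$. The combinatorics of this decomposition therefore does not depend on $p$. Upon subdividing any cells having more than three vertices, we obtain near each $p$ a geodesic triangulation with sides at least $0.9\epsilon$ and circumradii at most $1.1\epsilon$. Its angles are thus bounded away from $0$ and $\pi$.

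Choose $\delta\ll\epsilon$, and let $V\subseteq S_1\mathbb H^3$ be the preimage of a finite, $\delta$-dense subset of $S_1M$. Using a fixed, equivariant, Borel rule, label each $x\in X$ by some $v\in V$ within distance $\delta$ of $\hat e(x)$. Move $x$ to the nearby point lying over $z_v$, and draw the edges as lifts of the arcs $a(v,v')$. After rescaling by $1/\epsilon$, this perturbs each of the above geodesic triangulations by an amount which tends uniformly to zero in the $C^1$ sense with $\epsilon$ and $\delta/\epsilon$. It thus defines a triangulation of $S$. Since the three labels of a triangle are close to one another, only finitely many tiles occur modulo $\Gamma$.

To choose $X$ at random, take a Poisson process of intensity $w\otimes dt$ over $S\times[0,\infty[$, and accept each point unless an earlier accepted point lies within distance $\epsilon$. This is almost surely well-defined, since the expected number of backward chains of $n$ steps, each of length at most $\epsilon$, starting from a point at time $t$, is at most $(Ct)^n/n!$. Almost surely, the accepted set is $\epsilon$-dense and no cell requires subdivision. $\square$

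We call such triangulations *tilings*. Their triangles have small diameter and energy bounded below, and their vertices have bounded valence. The three labels of any tile lie in distinct $\Gamma$-orbits.

Let $\mathcal P$ be a set of representatives modulo $\Gamma$ of these tiles and their complements. Fix $o\in\mathbb H^3$. Over any surface assembled from copies of given polygons in $\hat{\mathbb C}$, let $\sigma$ denote the piecewise smooth metric which equals $\sigma_o$ over each polygon. Viewing a tiled sheet as assembled from elements of $\mathcal P$, we have
$$C^{-1}\sigma\leqslant g\leqslant C\sigma.\tag{4.1}$$

**Lemma 4.2**

*For $T\geqslant2$, there are at most $C^TT^n$ closed $k$-surfaces such that $W\leqslant T$ and $|\chi|\leqslant n$.*

**Proof:** A tiling of such a surface has at most $CT$ edges. In particular $|\chi|\leqslant CT$. Choose a spanning tree of its $1$-skeleton, and a spanning tree of its dual graph which does not cross the first. There remain $|\chi|+2$ edges, which we call *leftover* edges. Together with the first tree, they cut the surface into a single polygon. The tiled surface is thus determined by

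(1) the first tree, as a plane tree, with the halves of the leftover edges attached;

(2) the pairing of these half-edges; and

(3) the triangulation of the polygon, with an identification of each triangle with an element of $\mathcal P$.

There are at most $C^T$ choices for each of (1) and (3), and at most $(CT)^{|\chi|+2}$ for (2). Since $\Gamma$ acts freely on $V$, the labels determine the gluing maps. These data therefore determine the $\Gamma$-surface, and the result follows. $\square$

We now describe our surgery. Pairs of fixed points of elements of $\Gamma$ are dense in $\hat{\mathbb C}\times\hat{\mathbb C}$. Thus, given non-empty open subsets $O,O'\subseteq\hat{\mathbb C}$, upon taking a high power, we find $\gamma\in\Gamma$ and disjoint, closed, round disks $D\subseteq O$ and $D'\subseteq O'$ such that $\gamma$ maps the exterior of $D$ onto the interior of $D'$. Removing the interiors of these disks and identifying their boundaries by $\gamma$ produces a *neck*.

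When $O=O'$ is the interior of a closed, round disk $\Delta$, this turns $\Delta$ into a one-holed torus $Q$ with boundary $\partial\Delta$. We call $\partial D$ its *meridian*. A *handle* of a closed $\Gamma$-surface $Y$ is a subsurface which finitely covers such a torus. Every closed lift of the meridian to a handle has non-zero intersection number with the preimage of a longitude, and is therefore essential in $Y$. Consequently, any lift to $\tilde Y$ of the meridian, traversed once, has distinct end-points with the same image under $\phi$.

Let $Y$ be assembled from polygons, and let $(S,p)$ be a marked, tiled sheet. We say that $y\in Y$ is *$R$-modelled* on $(S,p)$ whenever there exists a local homeomorphism $j:B(p,R)\to Y$, sending $p$ to $y$, which over each tile is the identification with another copy of the same element of $\mathcal P$. Such a map preserves $\sigma$ and the $\Gamma$-structure and, since $B(p,R)$ is a disk, it lifts to $\tilde Y$.

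A family of closed, connected $\Gamma$-surfaces of genus at least $2$, each with distinguished handles, is said to be *admissible* whenever

(a) its members are assembled from a fixed, finite list of polygons, with only finitely many configurations about each polygon, and the handles are polygon-preserving covers of finitely many fixed tori $Q$; and

(b) for all $R$, there exists $R'$ such that every point at $\sigma$-distance greater than $R'$ from the handles is $R$-modelled on some tiled sheet.

Every member is a closed $k$-surface, with its own metric $g$ and form $w$. The following shadowing lemma is our key estimate.

**Lemma 4.3**

*Over any admissible family, (4.1) holds with a uniform constant. Furthermore, for all $f\in C^0(\mathcal L)$ and $\eta>0$, there exists $R$ such that, if $y\in Y$ is $R$-modelled on $(S,p)$ by $j$, then*
$$|f(\tilde Y,y)-f(S,p)|<\eta\qquad\text{and}\qquad|(j^*w/w)(p)-1|<\eta.$$

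**Proof:** By (a), there exists $\rho>0$ such that, in the chart of any polygon, the disk of spherical radius $\rho$ about any of its points lifts through that point. The upper bound for $g$ follows by Lemma 3.4.

Denote $b:=g/\sigma$, and suppose that the lower bound fails. There then exist members $Y_m$ and points $y_m$ such that $b(y_m)\to0$ and $b\geqslant b(y_m)/2$ over $Y_m$. Develop $\tilde Y_m$ using the chart of the polygon containing $y_m$, and denote $z_m:=\phi(y_m)$. Let $D_m$ denote the disk of radius $r/2$ about $z_m$ in the visual metric of $e(y_m)$, and let $s_m$ denote its lift through $y_m$. At $z_m$, the Poincaré metric of $D_m$ is a fixed multiple of $b(y_m)\sigma_o$. Upon extracting a subsequence, the complements of these disks thus shrink to a point $\xi$, and $(z_m)$ converges. Its limit is not $\xi$, for otherwise $s_m$ and the lift of the disk of radius $\rho$ about $z_m$ would join to give a lift of the whole of $\hat{\mathbb C}$.

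Choose an affine coordinate $z$ in which $\xi=\infty$. Since the round disks $D_m$ exhaust $\mathbb C$, their Poincaré densities, divided by their values at $z_m$, converge locally uniformly to $1$. By Lemma 3.4, for any $L$, and for large $m$, we thus have $s_m^*g\leqslant Cb(y_m)|dz|^2$ over $\{|z-z_m|\leqslant L\}$. By the choice of $y_m$,
$$s_m^*\sigma\leqslant C|dz|^2\quad\text{over}\quad\{|z-z_m|\leqslant L\},\tag{4.2}$$
where $C$ does not depend on $L$. Upon extracting again, there are two cases.

Suppose first that $(y_m)$ remains within bounded distance of the handles. By (a), we may suppose that a fixed, connected, developed surface $(\Omega,\phi)$ embeds in every $\tilde Y_m$ as a neighbourhood of the polygon containing $y_m$, and that it contains a lift of a meridian. In particular, $\phi$ is not injective over $\Omega$. However, $\Omega':=\Omega\setminus\phi^{-1}(\infty)$ is connected so that, by uniqueness of lifts, over any of its compact subsets, the embedding coincides for large $m$ with $s_m\circ\phi$. Thus $\phi$ is injective over $\Omega'$ and, being open, over $\Omega$. This is absurd.

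Suppose now that $y_m$ is $R_m$-modelled on $(S_m,p_m)$ by $j_m$, where $R_m\to\infty$. Consider a straight segment of length at most $L$ leaving $z_m$, and lift it to $S_m$ starting at $p_m$. For as long as this lift exists and remains in $B(p_m,R_m)$, its image under $j_m$ is the lift given by $s_m$. By (4.1) applied to $S_m$, and by (4.2), its length is thus at most $CL$. By completeness, for large $m$, every such segment lifts in its entirety, so that the disk $\{|z-z_m|<L\}$ lifts to $S_m$. By Lemma 3.4, the metric of $S_m$ at $p_m$ is at most $4\kappa L^{-2}|dz|^2$. For large $L$ this contradicts (4.1), and the lower bound follows.

Finally, the maps $j$ are now uniformly locally bilipschitz for the metrics $g$. Both $f$ and the density of $w$ with respect to $\phi^*\sigma_o$ are continuous functions of marked sheets in $\mathbb H^3$. If the second assertion failed, then Theorem 3.1 would yield a convergent sequence of models contradicting Lemma 3.5. This completes the proof. $\square$

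**5 - Closing.** Invariant measures satisfy the *mass transport principle*: for every non-negative Borel function $F$ of doubly marked sheets,
$$\int_{\mathcal L}\int_SF(S,p,q)\,w(q)\,d\mu(S,p)=\int_{\mathcal L}\int_SF(S,q,p)\,w(q)\,d\mu(S,p).\tag{5.1}$$
Indeed, when $F$ is supported on pairs joined along a given chain of flow boxes, this is holonomy invariance, and the general case follows by countable decomposition.

A random rooted graph is *unimodular* whenever it satisfies the discrete form of (5.1) (see [2]). Angel–Hutchcroft–Nachmias–Ray show in [5] that unimodular cell decompositions of the plane of bounded degree have invariant random spanning trees. As explained there, together with the work [8] of Elek–Lippner, this yields the following result.

**Theorem 5.1, Angel–Hutchcroft–Nachmias–Ray, Elek–Lippner**

*Consider a unimodular, random, rooted, locally finite cell decomposition of the plane of bounded degree, whose vertices and half-edges carry marks in a finite set. There exist finite marked graphs $G_m$ such that, for all $R$, the law of the ball of radius $R$ about a uniformly chosen vertex of $G_m$ converges to that of the ball of radius $R$ about the root.*

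**Lemma 5.2**

*The positive multiples of the measures $\mu_Y$ of closed $k$-surfaces are dense in $\mathcal M$.*

**Proof:** Choose $\mu\in\mathcal M_1$. Sample $(S,p)$ according to $\mu$, tile $S$ at random as in Lemma 4.1, and let $\tau$ denote the triangle containing $p$. Bias the law by $1/w(\tau)$, and let $\mathbb E$ denote the resulting expectation. By (5.1), the dual graph of the tiling, rooted at $\tau$, is unimodular and, for all $f\in C^0(\mathcal L)$,
$$\mathbb E\Big[\int_\tau fw\Big]=\mathbb E[w(\tau)]\int f\,d\mu.\tag{5.2}$$
Mark each vertex of this graph by its element of $\mathcal P$, and each half-edge by the side that it crosses. Let $G_m$ be as in Theorem 5.1, and let $n_m$ denote its number of vertices. Call a vertex *good* whenever its ball of radius $R_m$ is isomorphic to a ball in the dual graph of a tiled sheet. If $R_m$ tends to infinity sufficiently slowly, then all but $o(n_m)$ vertices are good.

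We first construct a closed, branched surface. Take one tile for each good vertex, and glue these along the edges of $G_m$ which join good vertices. Only $o(n_m)$ sides remain free. Let $\partial$ denote the boundary homomorphism from $\mathbb Z^{\mathcal P}$ to the abelian group generated by the $\Gamma$-orbits of labelled sides, subject to $a(v',v)=-a(v,v')$. Since $\Gamma$ is torsion-free, this group is free. The sum of the free sides lies in the image of $\partial$, and has norm $o(n_m)$. Since $\partial$ is a fixed homomorphism of lattices, the opposite of this sum is the boundary of an integer chain of norm $o(n_m)$. Upon replacing tiles by their complements, we may suppose that this chain has non-negative coefficients.

Add the corresponding tiles. Each orbit now occurs equally often with its two orientations amongst the free sides, and we pair these in any manner. This yields a closed surface $Z_m$, which is a $\Gamma$-surface away from its vertices. The holonomy about a vertex fixes its label, and is therefore trivial. Each vertex is thus a branch point of some degree $d\geqslant1$, which is at most its valence.

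Call a tile *defective* whenever one of its sides was paired in this last step. A component having no such tile contains at least $R_m$ tiles, so that $Z_m$ has $o(n_m)$ components. We select one tile in each component and also call it defective. Call the vertices of defective tiles *singular*. For large $m$, a sufficiently long chain of non-defective tiles about a vertex closes up, as it does in a tiled sheet, after a bounded number of steps. Non-singular vertices are therefore unbranched, and the valences of the singular vertices sum to $o(n_m)$.

We now remove the branch points. Choose, equivariantly in $v\in V$, a small round disk $\Delta_v$ about $z_v$ and a one-holed torus $Q_v$ with boundary $\partial\Delta_v$. A singular vertex of label $v$ and degree $d$ has a neighbourhood which is the $d$-fold branched cover of $\Delta_v$. Let the two generators of $\pi_1(Q_v)$ act on two copies of $\mathbb Z/d\mathbb Z$, the first by rotating one copy, and the second by exchanging the two. Their commutator consists of two $d$-cycles, so that the corresponding cover of $Q_v$ has two boundary components, each of degree $d$. Take two copies of $Z_m$ and, for each singular vertex, replace its two neighbourhoods by this cover.

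Finally, join the components in a chain by necks placed inside the selected tiles. For this we fix two disjoint, small, open sets in each element of $\mathcal P$, one for incoming and one for outgoing necks, and a single neck for each ordered pair of elements of $\mathcal P$.

We obtain a closed, connected $\Gamma$-surface $Y_m$. It has at least three handles, and thus has genus at least $2$. Since every defective or modified tile touches a handle, and since $R_m\to\infty$, the family $(Y_m)$ is admissible.

For any fixed $R$, only $o(n_m)$ polygons lie within distance $R$ of the handles and, by Lemma 4.3, their total energy is $o(n_m)$. By the same lemma, the integral of $fw$ over any other tile differs from its integral over the root of any tiled sheet having the same neighbourhood by an error which, as $m\to\infty$, becomes arbitrarily small with $1/R$. Since the frequencies of these neighbourhoods converge to their probabilities,
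$$\lim_{m\to\infty}\frac1{2n_m}\int f\,d\mu_{Y_m}=\mathbb E\Big[\int_\tau fw\Big],$$
and the result follows by (5.2). $\square$

**Lemma 5.3**

*For every closed $k$-surface $S$, there exist $C>0$ and families $\mathcal S_d$ of closed $k$-surfaces such that*

*(1) $\mu_Y/d$ converges to $\mu_S$ as $d\to\infty$, uniformly for $Y\in\mathcal S_d$; and*

*(2) the elements of $\mathcal S_d$ cover at least $C^{-d}(d!)^{|\chi(S)|}$ distinct primitive $k$-surfaces.*

**Proof:** Choose $c>0$ such that $K_g\leqslant-2c$ over $S$. Tile $S$, let $\Delta$ be a round disk in the interior of a tile, and let $Q$ be a one-holed torus with boundary $\partial\Delta$. Upon replacing $\gamma$ by a high power in the construction of $Q$, we may suppose that the meridian is homotopic to the core of an annulus in $Q$, in whose Poincaré metric this core is shorter than $r\sqrt c$.

By [14], the number of subgroups of index $d$ in $\pi_1(S)$ is asymptotic to $2d(d!)^{|\chi(S)|}$. Each defines a cover of $S$ with a distinguished lift of $\Delta$. Let $\mathcal S_d$ consist of the surfaces obtained upon replacing this one lift by $Q$. The union of these families is admissible, and (1) follows by Lemma 4.3.

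We claim that each $Y\in\mathcal S_d$ arises from at most $Cd$ subgroups. Fix $z_0\in\partial\Delta$, and let $y_0$ denote the corresponding point of $\partial Q$. The point $y_0$, together with the chart about it, locates $\partial Q$ in $Y$. It thus determines the cover, the germ of its projection onto $S$, and therefore the subgroup. By Lemma 4.3 and the first step of the proof of Lemma 3.5, in this chart, $e(y_0)$ lies in a fixed compact set. Each ball of radius $r$ in $Y$ carries boundedly many charts in which its image meets this set, and in each of these $z_0$ has at most one preimage. Since $Y$ is covered by $Cd$ such balls, the claim follows.

Now let $Y_0$ denote the primitive surface covered by $Y$. The set $\{K_g>-c\}\subseteq Y$ is non-empty, for otherwise, by the Ahlfors–Schwarz Lemma, the core of the above annulus would be an essential loop shorter than $r$. By Lemma 4.3, this set lies within bounded distance of $Q$. Since it is a union of fibres of $Y\to Y_0$, and since these fibres are $r$-separated, the degree of this cover is bounded independently of $d$. As $\pi_1(Y_0)$ has at most $Cd$ generators, $Y_0$ has at most $C^d$ covers of such degree, and (2) follows. $\square$

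We now prove our first two results.

**Proof of Theorem 1.2:** Let $M$ be as in the introduction. After rescaling, its curvature is at most $-1$ and $k<1$. By the geometrisation theorem, $M$ also carries a hyperbolic metric. Theorem 3.3, applied to the equivariant homeomorphism between the two ideal boundaries, yields a leaf-preserving homeomorphism between the two Labourie spaces. This preserves compact leaves, their finite covers and their Euler characteristics. It transports transverse measures, and so induces a linear homeomorphism between the cones $\mathcal M$ which respects the measures $\mu_S$. By compactness of $\mathcal M_1$, it changes energies by a bounded factor. Lemmas 4.2, 5.2 and 5.3 therefore hold for $M$.

A closed $k$-surface has the same normalised measure as the primitive surface that it covers, so that the first assertion follows from Lemma 5.2. By (1.2) and Lemma 4.2, for every non-empty $U\subseteq\mathcal M_1$,
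$$\log N(T,U)\leqslant\big(\sup\nolimits_Uh\big)T\log T+CT.\tag{5.3}$$
Conversely, suppose that $U$ is open, and that $\overline\mu_S\in U$. Choose $\eta>0$, and denote $d:=\lfloor(1-\eta)T/W(S)\rfloor$. For large $T$, every element of $\mathcal S_d$ has energy at most $T$ and normalised measure in $U$, and so does the primitive surface that it covers. By Lemma 5.3 and (1.2),
$$\liminf_{T\to\infty}\frac{\log N(T,U)}{T\log T}\geqslant(1-\eta)h(\overline\mu_S).$$
Since such measures $\overline\mu_S$ are dense in $U$, and since $h$ is continuous, the result follows. $\square$

**Proof of Theorem 1.1:** Apply Theorem 1.2 with $U=\mathcal M_1$, and use (1.2). When $M$ is hyperbolic, $\text{Sec}=-1$ and $H\geqslant\sqrt k$, so that $h\leqslant(1-k)/2\pi\sqrt k$, with equality for $\lambda$. $\square$

**Remark 5.1.** Consider a hyperbolic manifold containing a closed, embedded, two-sided, totally geodesic surface $\Sigma$. Replace the metric of a collar by $dt^2+u(t)^2g_\Sigma$, where $u$ is even and $(u')^2=q(u)u^2-1$. Here $q$ is non-increasing and $C^1$-close to $1$, equals $a>1$ for $u\leqslant u_1$, where $u_1>1$, and equals $1$ near the boundary of the collar. The sectional curvatures lie between $-q$ and $-q-uq'/2$, and thus in $[-a,-1/2]$. For small $k$, the level set along which $u'/u=\sqrt k$ lies in $\{u<u_1\}$. It is a closed, umbilic $k$-surface with $\text{Sec}=-a$. The estimate of Remark 1.1 is thus attained, although the curvature is not constant.

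**6 - Equidistribution.** We suppose again that $M$ is hyperbolic, we denote $h_0:=(1-k)/2\pi\sqrt k$, and we call $\mu\in\mathcal M_1$ *maximal* whenever $h(\mu)=h_0$. The support of a maximal measure is a union of totally umbilic leaves, and is thus contained in $\mathcal F$. Invariant measures over $\mathcal F$ identify with $\text{PSL}(2,\mathbb R)$-invariant measures over $\Gamma\backslash\text{PSL}(2,\mathbb C)$. By Ratner's Theorem [15], the ergodic ones are $\lambda$ and the measures of the countably many closed Fuchsian $k$-surfaces. Every maximal measure therefore has the form
$$\mu=t\lambda+\mu',\tag{6.1}$$
where $\mu'$ is carried by closed Fuchsian $k$-surfaces. To distinguish between these measures, we refine our estimates at the exponential scale.

**Lemma 6.1**

*If $M$ contains a closed, immersed, totally geodesic surface, then $N(T)\geqslant C^{-T}T^{h_0T}$ for all large $T$.*

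**Proof:** Let $S$ be a closed Fuchsian $k$-surface, and let $Y\in\mathcal S_d$ be obtained from the cover $S'$. Let $g_0$ denote the hyperbolic metric of $S'$, and let $\ell$ denote the distance in this metric to the distinguished lift of $\Delta$. The universal cover of $S'$ is a round disk, and the ball of radius $\ell$ about any point is a round disk which lifts to $\tilde Y$. By Lemma 3.4, wherever $\ell\geqslant1$, the metric of $Y$ satisfies
$$g\leqslant\kappa\coth^2(\ell/2)g_0\leqslant(1+C\exp(-\ell))\kappa g_0.$$
The set $\{\ell\leqslant R\}$ has area at most $C\min(\exp(R),d)$, so that the integral of $\exp(-\ell)$ is $O(\log d)$. By Lemma 4.3, the remainder of $Y$ has bounded area. Since $\kappa g_0$ is the metric $g$ of $S'$, it follows that $\text{Area}_g(Y)\leqslant d\,\text{Area}_g(S)+O(\log d)$.

By (3.1), every closed $k$-surface satisfies $\text{Area}_g=2W+2\pi|\chi|(1+k)/(1-k)$. Thus $W(Y)\leqslant dW(S)+O(\log d)$. The result follows by Lemma 5.3, with $d=T/W(S)-O(\log T)$. $\square$

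**Lemma 6.2**

*Let $\mu$ be as in (6.1), with $t>0$. For all $\Lambda>1$, there exists a neighbourhood $U$ of $\mu$ such that $N(T,U)\leqslant\Lambda^{-T}T^{h_0T}$ for all large $T$.*

**Proof:** By Lemma 4.2, it suffices to count those surfaces $S$ for which $T/2\leqslant W(S)\leqslant T$ and $\overline\mu_S\in U$. Tile $S$, and choose trees as in the proof of that lemma. We will choose small $\theta$, $\delta$, $\eta$ and $U$, in this order. The constants $C$ and $c$ will not depend on these choices.

Along sheets in $\mathbb H^3$, define $P:=\cosh(t_k)\nu-\sinh(t_k)e$. This function is constant over each Fuchsian sheet. Given a vertex $p$ of $S$, lift it so that its label lies in a fixed set of representatives of $V/\Gamma$. Then $P(p)$ lies in a fixed compact subset of $\mathbb R^{3,1}$. We define the *colour* of $p$ to be the cube containing $P(p)$ in a grid of side $\eta$, and we call $p$ *calm* whenever, in this lift, $P$ varies by less than $\eta$ over $B(p,1)$. Since $\mu$ is supported in $\mathcal F$, for small $U$, at most $\theta T/\log(1/\eta)$ vertices are not calm.

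There are at most $C\eta^{-4}$ colours. However, the colour of a calm vertex and the $\Gamma$-orbit of an edge leaving it determine the colour of the other end-point up to $C$ choices. We may thus add to item (1) in the proof of Lemma 4.2 the colour of every vertex, and of the far end-point of every half-edge, whilst still having at most $C^T$ possibilities for large $T$.

Call a colour *rare* whenever it is carried by at most $\delta T$ vertices. We claim that at least $cT$ leftover edges join vertices of rare colours. Granting this, each of the corresponding half-edges has at most $C\delta T$ possible partners. Since $|\chi|\leqslant h_0T$, the number of surfaces is then at most $C^T\delta^{cT}T^{h_0T}$, and the result follows for small $\delta$.

It remains to prove the claim. Let $Z$ be a finite union of compact leaves such that $\mu'(\mathcal L\setminus Z)<\theta$. Choose open neighbourhoods $O_1\subseteq O_2$ of $Z$ such that $\mu(\overline O_2\setminus Z)<\theta$, and such that $O_2$ contains every point within leafwise distance $1$ of $O_1$. Let $\Sigma$ denote the union of those triangles of $S$ whose images in $\mathcal L$ do not meet $O_1$. Those which touch $\partial\Sigma$ lie in $\overline O_2\setminus O_1$ so that, for small $U$, there are at most $C\theta T$ of them.

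The set $\Sigma$ contains every point of $S$ outside $\overline O_2$, and $\mu(\mathcal L\setminus\overline O_2)\geqslant t-\theta$. Since $K_g$ is non-positive, and is a negative constant over $\mathcal F$, for $\theta<t/2$ and small $U$, its integral over $\Sigma$ is at most $-cT$. The edges of the tiling have bounded length and geodesic curvature so that, upon summing the Gauss–Bonnet formula over the triangles of $\Sigma$,
$$n_1-n_0-n_2\geqslant cT-C\theta T,$$
where $n_i$ denotes the number of its $i$-cells. At most $n_0$ edges of $\Sigma$ lie in the first tree, and at most $n_2$ of its interior edges cross the second. Thus $\Sigma$ contains at least $cT-C\theta T$ leftover edges.

Finally, given a colour $q$, let $E_q\subseteq\mathcal L$ denote the closed set of marked sheets having a lift, based in a suitable fixed compact set, for which $P$ lies within distance $\eta$ of $q$. Every calm vertex of colour $q$ is the centre of a ball of fixed radius contained in $E_q$. Since $P$ defines a submersion from $S_1\mathbb H^3$ to de Sitter space, $\lambda(E_q)$ tends to zero with $\eta$, uniformly in $q$.

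At most $C/\delta$ colours are not rare. For small $\eta$, the union $E$ of any $C/\delta$ of the sets $E_q$ satisfies $\lambda(E)<\theta$, and therefore $\mu(E\setminus O_1)<2\theta$. There are finitely many such unions so that, for small $U$, $\overline\mu_S(E\setminus O_1)<3\theta$ for all of them. It follows that all but $C\theta T$ vertices of $\Sigma$ have rare colours. Since valences are bounded, the claim holds for small $\theta$, and this completes the proof. $\square$

**Proof of Theorem 1.3:** Let $U$ be an open neighbourhood of the set of maximal measures. By compactness, the supremum of $h$ over its complement is less than $h_0$. By (5.3) and Theorem 1.1, for some $c>0$, and for all large $T$,
$$N(T,\mathcal M_1\setminus U)\leqslant T^{-cT}N(T).\tag{6.2}$$
In the first case, by (6.1), $\lambda$ is the only maximal measure, and the result follows.

In the second case, let $\Pi_T$ denote the law of $\overline\mu_S$, where $S$ is chosen uniformly amongst the primitive, closed $k$-surfaces of energy at most $T$. Every accumulation point of $(\beta_T)$ is the barycentre of some accumulation point $\Pi$ of $(\Pi_T)$. By (6.2), $\Pi$ is supported in the set of maximal measures. By Lemmas 6.1 and 6.2, every maximal measure with $t>0$ has an open neighbourhood whose $\Pi_T$-measure tends to zero, and thus lies outside the support of $\Pi$. Every element of this support is therefore carried by the closed Fuchsian $k$-surfaces, and so too is the barycentre, as desired. $\square$

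**7 - Bibliography.**

[1] Al Assal F., Limits of asymptotically Fuchsian surfaces in a closed hyperbolic 3-manifold, arXiv preprint, (2023)

[2] Aldous D., Lyons R., Processes on unimodular random networks, *Electron. J. Probab.*, **12**, (2007), 1454–1508

[3] Alvarez S., Lowe B., Smith G., Foliated Plateau problems and asymptotic counting of surface subgroups, arXiv preprint, (2022)

[4] Alvarez S., Lowe B., Smith G., Rigidity of the hyperbolic marked energy spectrum and entropy for $k$-surfaces, arXiv preprint, (2024)

[5] Angel O., Hutchcroft T., Nachmias A., Ray G., Hyperbolic and parabolic unimodular random maps, *Geom. Funct. Anal.*, **28**, (2018), 879–942

[6] Bowen R., Periodic orbits for hyperbolic flows, *Amer. J. Math.*, **94**, (1972), 1–30

[7] Calegari D., Marques F. C., Neves A., Counting minimal surfaces in negatively curved 3-manifolds, *Duke Math. J.*, **171**, (2022), 1615–1648

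[8] Elek G., Lippner G., Sofic equivalence relations, *J. Funct. Anal.*, **258**, (2010), 1692–1708

[9] Kahn J., Marković V., Counting essential surfaces in a closed hyperbolic three-manifold, *Geom. Topol.*, **16**, (2012), 601–624

[10] Kahn J., Marković V., Smilga I., Geometrically and topologically random surfaces in a closed hyperbolic 3-manifold, arXiv preprint, (2023)

[11] Labourie F., Problèmes de Monge–Ampère, courbes pseudo-holomorphes et laminations, *Geom. Funct. Anal.*, **7**, (1997), 496–534

[12] Labourie F., Un lemme de Morse pour les surfaces convexes, *Invent. Math.*, **141**, (2000), 239–297

[13] Labourie F., Random $k$-surfaces, *Ann. of Math.*, **161**, (2005), 105–140

[14] Müller T. W., Puchta J.-C., Character theory of symmetric groups and subgroup growth of surface groups, *J. London Math. Soc.*, **66**, (2002), 623–640

[15] Ratner M., On Raghunathan's measure conjecture, *Ann. of Math.*, **134**, (1991), 545–607

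[16] Sigmund K., On the space of invariant measures for hyperbolic flows, *Amer. J. Math.*, **94**, (1972), 31–37

[17] Smith G., Möbius structures, hyperbolic ends and $k$-surfaces in hyperbolic space, arXiv:2104.03181

[18] Smith G., On the asymptotic Plateau problem in Cartan–Hadamard manifolds, arXiv:2107.14670

[19] Smith G., On quasicomplete $k$-surfaces in 3-dimensional space-forms, arXiv preprint, (2022)
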